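\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\D}{\mathcal D}
\newcommand{\Bd}{\partial}

\begin{document}
\title{Classification of 1-bridge torus knots in the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A 1-bridge torus knot is described by a pair of curves on a twice-punctured torus. We determine when two such diagrams give the same knot in $S^3$. Outside the family of 2-bridge knots a single move suffices, and it applies only to knots built from a 2-bridge link and a torus knot. Every 1-bridge torus knot in $S^3$ has at most two diagrams. A hyperbolic one that is not 2-bridge has at most two $(1,1)$-decompositions up to isotopy, and has only one unless it is obtained by twisting one component of a 2-bridge link along the other.
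\end{abstract}
\maketitle

\section{Introduction}

A normal form for a family of knots becomes a classification once one knows which normal forms give the same knot. For 2-bridge knots and links both steps are due to Schubert \cite{Sch}: the unoriented links $b(n,h)$ and $b(n',h')$ are the same if and only if $n=n'$ and $h'\equiv h^{\pm1}\pmod n$. A knot $K\subset S^3$ is a \emph{1-bridge torus knot}, or a \emph{$(1,1)$-knot}, if some torus $P$ splits $S^3$ into solid tori $V_1,V_2$, each meeting $K$ in one trivial (boundary-parallel) arc. We call $P$ a \emph{decomposition} of $K$. Knots are unoriented and are considered up to orientation-preserving homeomorphism. Isotopies of decompositions preserve $K$.

Choi and Ko \cite{CK} parameterized these knots by analogues of the normal forms of Schubert and Conway. Other parameterizations were given by Cattabriga and Mulazzani \cite{CM}, Rasmussen \cite{Ra} and Fr\'\i as \cite{Fr}. All of them describe a knot together with a decomposition. A classification therefore requires comparing the different decompositions of one knot.

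This comparison was made for torus knots by Morimoto \cite{Mo}, for 2-bridge knots by Kobayashi and Saeki \cite{KS}, and for satellite knots by Morimoto and Sakuma \cite{MS} and Hayashi \cite{H1}. For the remaining hyperbolic knots, a theorem of Tomova \cite{To} gives uniqueness when the decomposition has distance at least five. Uniqueness fails for the $(-2,3,7)$-pretzel knot \cite{HS}. The closest earlier work is Hayashi's \cite{H2}. He showed that if a knot which is neither 2-bridge nor a satellite has two non-isotopic decompositions, then either it is obtained by twisting one component of a 2-bridge link along the other, or the two tori can be made to share a twice-holed torus in a special way. This statement leaves the second alternative open and does not bound the number of decompositions.

In this paper we complete the classification in $S^3$. A knot obtained by twisting a 2-bridge link has two natural decompositions (see \cite[Section 1]{GH}), and we call the passage from one to the other a \emph{flip}. We prove that any two decompositions of a hyperbolic knot that is not 2-bridge are isotopic or differ by one flip, and that a decomposition has at most one flip (Theorem~\ref{thm:hyp}). So there are at most two decompositions, and this bound is attained. We then list all pairs of diagrams that represent the same knot (Theorem~\ref{thm:class}). The normal forms of \cite{CK} also cover knots in lens spaces, which we do not classify here.

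Section 2 introduces diagrams and flips. In Section 3 we show that two decompositions can be made to share a pants decomposition. We use sweepouts as in \cite{RS,KS}, with a labelling of levels adapted from Li \cite{Li}. In Section 4 we recover the second decomposition from the shared curves. Section 5 contains the classification.

\section{Diagrams on a twice-punctured torus}

\subsection{Curves that bound disks}
Let $t$ be a trivial arc in a solid torus $V$, and let $F=\Bd V-t$, with punctures $z,w$. A simple closed curve in $F$ is \emph{trivial} if it bounds a disk, \emph{peripheral} if it bounds a once-punctured disk, and \emph{essential} otherwise. A \emph{separating curve} will mean an essential one; it cuts $F$ into a once-holed torus and a twice-punctured disk. We write $i(\cdot,\cdot)$ for geometric intersection number in $F$. Homology is taken in the closed torus. Punctures count as holes, so a once-punctured annulus is a pair of pants. We use three elementary facts.

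\begin{enumerate}
\item[(F1)] A pair of pants in $F$ with no trivial boundary curve has type $(\ell,\ell',z)$, $(\ell,\ell,\delta)$ or $(\delta,z,w)$. Here $\ell,\ell'$ are non-isotopic nonseparating curves, $\delta$ is separating, and $z,w$ stand for peripheral curves.
\item[(F2)] A four-holed sphere in $F$ with no trivial boundary curve is the complement of a nonseparating curve $\ell$. Two distinct essential curves in $F-\ell$ fill it. Their intersection number is $0$ mod $4$ if both separate $F$, and $2$ mod $4$ if exactly one does.
\item[(F3)] Let a multicurve be in minimal position with a nonseparating curve $\alpha$, and cut along $\alpha$ to get boundary circles $\alpha_\pm$. No resulting arc with both ends on one circle separates the other circle from both punctures.
\end{enumerate}
For (F3), note that if such an arc had its ends on $\alpha_+$, then every arc leaving $\alpha_-$ would end on $\alpha_+$. So $\alpha_+$ would carry more endpoints than $\alpha_-$.

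Let $\Delta$ be a meridian disk of $V$ disjoint from $t$, and let $\alpha=\Bd\Delta$. Let $\D(\alpha)$ be the set of essential curves $\gamma$ with $i(\gamma,\alpha)=0$. Its nonseparating members other than $\alpha$ are called \emph{cut curves}. The next lemma is standard (compare \cite{Sa}).

\begin{lem}\label{lem:disk}
An essential curve bounds a disk in $V$ meeting $t$ at most once if and only if it lies in $\D(\alpha)$. The disk meets $t$ exactly when the curve is a cut curve, and cutting $V$ along it then gives a trivial 2-string tangle.
\end{lem}
\begin{proof}
Cutting along $\Delta$ gives a ball with an unknotted arc, and the assertions about curves in $\D(\alpha)$ follow. Conversely, let $D$ be such a disk, with $\Bd D$ in minimal position with $\alpha$ and meeting it. Remove the circles of $D\cap\Delta$. Some outermost disk of $D-\Delta$ misses $t$, so its arc in $F$ does not separate $z$ from $w$. This contradicts (F3).
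\end{proof}

In particular $\alpha$ is determined by $(V,t)$. The \emph{diagram} of a decomposition $P$ is the pair $(\alpha,\beta)$ of these curves for $V_1$ and $V_2$, on the surface $F=P-K$ oriented as the boundary of $V_1$. Two diagrams are \emph{equivalent} if they are related by an orientation-preserving homeomorphism, or by an orientation-reversing one that exchanges the roles of $\alpha$ and $\beta$. Equivalence classes of diagrams correspond to triples $(S^3,K,P)$ up to orientation-preserving homeomorphism. The algebraic intersection number of $\alpha$ and $\beta$ is $\pm1$. If $\D(\alpha)$ and $\D(\beta)$ share a separating curve, then $i(\alpha,\beta)=1$ and $K$ is trivial.

\subsection{Flips}
Let $K$ be nontrivial. Following Hayashi's notion of a satellite diagram, we call a nonseparating curve $\ell$ a \emph{satellite curve} if it is disjoint from separating curves $\delta_1\in\D(\alpha)$ and $\delta_2\in\D(\beta)$. Its \emph{type} is $(p,q)=(i(\ell,\alpha),i(\ell,\beta))$. We have $p,q\ge1$, and $\ell$ determines $\delta_1$ and $\delta_2$. Orient the curves so that $\alpha\cdot\ell=p$ and $\beta\cdot\ell=q$, and put $\epsilon=\alpha\cdot\beta=\pm1$.

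In the four-holed sphere $F-\ell$, give $\delta_1$ the slope $1/0$. Then $\delta_2$ has a slope $h/2k$ with $k\ge1$, where $h$ is defined mod $2k$ and $i(\delta_1,\delta_2)=4k$. The numbers $p,q,\epsilon$ determine the homology classes of $\alpha$ and $\beta$ up to a Dehn twist along $\ell$. Each of these curves is the only one in its class that misses the corresponding $\delta_i$. So these data determine the diagram, which we denote by $D(k,h;p,q,\epsilon)$. Exchanging $V_1$ and $V_2$ gives the equivalence
\begin{equation}\label{eq:transpose}
D(k,h;p,q,\epsilon)\cong D(k,h^{-1};q,p,\epsilon).
\end{equation}

The knot lies in the solid torus $N$ obtained by thickening the annulus $P-\ell$. Its exterior in $N$ is the exterior of the 2-bridge link $b(2k,h)$, and $\ell$ is a meridian of the second component. The core of $N$ is a $(p,q)$-torus knot, framed by $P$, whose handedness is given by $\epsilon$. This framed knot does not change when $p$ and $q$ are exchanged. Hence
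\begin{equation}\label{eq:flip}
D(k,h;p,q,\epsilon)\quad\text{and}\quad D(k,h;q,p,\epsilon)
\end{equation}
represent the same knot. If $pq\ge2$, we call $\ell$ a \emph{flip curve}, and we call each diagram in \eqref{eq:flip} the \emph{flip} of the other.

For a flip curve of type $(p,1)$ the move can be seen directly. The disk bounded by $\delta_1$ cuts a solid torus disjoint from $K$ off $V_1$. Shrink it to a solid torus $U$ that meets $P$ in an annular neighborhood of $\ell$. Then $V_1-U$ and $V_2\cup U$ are solid tori with trivial arcs. We denote their common boundary by $P^*$. On $P^*$ the curves $\delta_1,\delta_2$ and the framing of $\ell$ are unchanged, and $\ell$ has type $(1,p)$. So the diagram of $P^*$ is the flip. Type $(1,q)$ is symmetric. In both cases $N$ is unknotted, and $K$ is obtained by twisting one component of $b(2k,h)$ along the other.

\begin{lem}\label{lem:k}
If $K$ is hyperbolic, every satellite curve has $\min(p,q)=1$ and $k\ge4$.
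\end{lem}
\begin{proof}
The link $b(2k,h)$ is not split. So if $p,q\ge2$, then $\Bd N$ is incompressible in the exterior of $K$ and bounds a torus knot exterior there, which is impossible. Thus the exterior of $K$ is a Dehn filling of the link exterior. For $k\le3$ the link is a torus link, and no filling is hyperbolic.
\end{proof}

\begin{lem}\label{lem:small}
Let $K$ be hyperbolic and not 2-bridge, and let $\gamma\in\D(\alpha)$, $\gamma'\in\D(\beta)$.
\begin{enumerate}
\item $i(\gamma,\gamma')>0$.
\item If $i(\gamma,\gamma')=1$, then both are cut curves.
\item If exactly one of them is separating, then $i(\gamma,\gamma')>2$.
\item If both miss some nonseparating curve, then $i(\gamma,\gamma')>4$.
\end{enumerate}
\end{lem}
\begin{proof}
If both are nonseparating, they are homologous to $\pm\alpha$ and $\pm\beta$. They then intersect, and no nonseparating curve misses both.

(1) Suppose they are disjoint, with $\gamma'$ separating, say. As $K$ is nontrivial, $\gamma$ is a cut curve. It lies in the once-holed torus bounded by $\gamma'$ and meets $\beta$ once. Move a neighborhood of the disk bounded by $\gamma$ from $V_1$ to $V_2$. What remains of $V_1$ is a trivial 2-string tangle. The disk bounded by $\gamma'$ splits the complementary ball into two balls with unknotted arcs. So $K$ is 2-bridge, a contradiction.

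(2) If, say, $\gamma'=\beta$, then the boundary of a neighborhood of $\gamma\cup\beta$ lies in $\D(\beta)$ and misses $\gamma$, contrary to (1).

(3) Suppose $\gamma'$ is separating and meets $\gamma$ twice. Then $\gamma$ meets the once-holed torus bounded by $\gamma'$ in one arc. By homology $\beta$ meets this arc once, contrary to (2).

(4) This follows from (3), (F2) and Lemma~\ref{lem:k}.
\end{proof}

\begin{prop}\label{prop:one}
A diagram of a hyperbolic knot has at most one flip curve.
\end{prop}
\begin{proof}
Let $\ell$ and $\tilde\ell$ be flip curves, and put all curves in minimal position. We may assume that $\ell$ has type $(p,1)$ with $p\ge2$. The curves $\alpha$ and $\ell$ cut $P$ into $p$ rectangles. One of them contains $\delta_1$ and both punctures; call the others \emph{empty}. In $F-\ell$, the curve $\alpha$ consists of $p$ parallel arcs that miss $\delta_1$, and $\beta$ is one arc that misses $\delta_2$. From their slopes, $i(\beta,\delta_1)=2k$, and $\beta$ crosses the band formed by the empty rectangles at least $k-1\ge3$ times. As $n=i(\alpha,\beta)$ is odd, $n\ge2k-1$.

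Suppose that $\tilde\ell$ has type $(1,q)$ with $q\ge2$. Then $|\ell\cdot\tilde\ell|\ge pq-1$, and $\tilde\ell$ is a single arc in the annulus $P-\alpha$. In the universal cover of this annulus, the arc crosses at least $pq-2$ consecutive rectangles from one $\ell$-side to the other. Only every $p$th rectangle has punctures, so at least $q-1$ of them are empty. In each of these $\tilde\ell$ meets $\beta$ at least three times. Hence $q\ge3(q-1)$, a contradiction.

So $\tilde\ell$ has type $(\tilde p,1)$ with $\tilde p\ge2$. Let $\tilde\delta_1\in\D(\alpha)$ be its separating curve. At most $k$ of the $n$ arcs of $\beta-\alpha$ meet $\delta_1$, so at least $(n-1)/2$ of them miss it. By (F3) these join $\alpha_+$ to $\alpha_-$, and any one of them determines $\delta_1$. The same holds for $\tilde\delta_1$. If $\tilde\delta_1\ne\delta_1$, then all arcs but at most one join $\alpha_+$ to $\alpha_-$. The number of exceptions is even, so there is none. Then all intersections of $\alpha$ and $\beta$ have the same sign and $n=1$, which is false.

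Thus $\tilde\delta_1=\delta_1$. In the once-holed torus bounded by this curve, $\beta$ has $k\ge4$ arcs. Only one meets $\ell$ and only one meets $\tilde\ell$. So some arc misses both, and $\tilde\ell=\ell$.
\end{proof}

\section{Common curves of two decompositions}

In Sections 3 and 4, $K$ is hyperbolic and not 2-bridge. The decomposition $P$ has sides $V_1,V_2$ and diagram $(\alpha,\beta)$. A second decomposition $Q$ has sides $W_1,W_2$ and diagram $(\alpha',\beta')$.

\subsection{Level curves}
Call a curve in $F$ \emph{rigid} if it has positive intersection number with both $\alpha$ and $\beta$. Call it \emph{even} or \emph{odd} according to its linking number with $K$. Separating curves are even. The odd non-rigid curves are the peripheral curves and the cut curves. The even non-rigid curves are the trivial curves, $\alpha$, $\beta$, and the separating curves in $\D(\alpha)\cup\D(\beta)$. Checking these possibilities against (F1) gives:
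\begin{enumerate}
\item[(F4)] If one boundary curve of a pair of pants in $F$ is even and not rigid, then the other two are isotopic or are both non-rigid.
\end{enumerate}
We use the same terms on $Q$.

Choose a spine of each $V_i$, consisting of a core circle and an arc joining it to $K$, so that the complement of the spines is $P\times(0,1)$ and meets $K$ in $\{z,w\}\times(0,1)$. Let $f\colon S^3\to[0,1]$ be the height function, with level tori $P_\tau$. A \emph{level curve} of a surface $\Sigma$ is a component of some $\Sigma\cap P_\tau$ that misses $K$ and along which the intersection is transverse. By projection it is also a curve in $F$.

If $\Sigma$ is in general position, level curves cut $\Sigma-K$ into disks, annuli and pairs of pants. The boundary of each of these disks is not rigid, since the disk surrounds a center or a point of a spine. Each pair of pants is a neighborhood of a component $G$ of a level set that contains one saddle or one puncture.

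Such a neighborhood can be \emph{flattened}, that is, rotated about the edges of $G$ onto a neighborhood of $G$ in $P_\tau$. At a saddle we rotate so as to match the co-orientations, and at a puncture we rotate in the direction that avoids $K$. In particular, its boundary curves bound a pair of pants in $F$. If $G$ contains two saddles, flattening is still possible when they have the same \emph{sign}, meaning that the co-orientations of $\Sigma$ and $P_\tau$ agree at both or at neither.

Part (1) of the next lemma is a version of Scharlemann's no-nesting lemma \cite{Sc}.

\begin{lem}\label{lem:nest}
\begin{enumerate}
\item If a disk in $S^3$ meets $K$ at most once and its boundary is a level curve, then this curve is not rigid.
\item A level curve of $Q$ is rigid on $Q$ if and only if it is rigid in $F$.
\item Rigid level curves that cobound an annulus in general position in $Q-K$ are isotopic in $F$.
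\end{enumerate}
\end{lem}
\begin{proof}
(1) Put the disk in general position and work outward through its pieces. In each pair of pants, the two inner curves are non-rigid by induction, and one of them bounds an unpunctured disk and so is even. By (F4) the outer curve is not rigid.

(2) A curve that is non-rigid on one torus bounds a disk meeting $K$ at most once. The disk can be chosen to start along that torus, hence transversely to the other. Apply (1) to the other torus.

(3) The pieces that separate the two ends of the annulus are annuli, and pairs of pants with one boundary curve trivial on $Q$. That curve is even and non-rigid in $F$, so (F4) applies.
\end{proof}

\subsection{A common pants decomposition}

\begin{prop}\label{prop:common}
After an isotopy, $P$ and $Q$ coincide near two disjoint curves $c_1,c_2$ that are rigid and non-isotopic on both tori. The curve $c_1$ is nonseparating on both, and $c_2$ is separating on both or on neither.
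\end{prop}
\begin{proof}
Let $Q_s$, $0\le s\le1$, be an isotopy of $Q$ from the boundary of a thin neighborhood of a spine of $W_1$ to the same surface for $W_2$. Take it in general position with respect to $f$, as in \cite{RS,KS}. Then $Q_s$ is in general position except for finitely many $s$. At each exceptional $s$ one event occurs: a birth or death of critical points, a non-generic intersection with a spine, or the appearance of two singular points (critical points or punctures) at the same height.

Give $s$ the label 1 if some level curve of $Q_s$ lies in $\D(\alpha')$, and the label 2 if some level curve lies in $\D(\beta')$. Both conditions are open. Distinct level curves are disjoint, so no $s$ has both labels, by Lemma~\ref{lem:small}(1). A small meridian of the core circle shows that $0$ has label 1 and $1$ has label 2. If $s$ is unlabelled, every level curve that is essential on $Q_s$ is rigid on $Q_s$, and so also in $F$.

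\smallskip
\emph{Case 1: some non-exceptional $s$ is unlabelled.} Since $\chi(Q-K)=-2$, two of the pairs of pants of $Q_s$ have no boundary curve trivial on $Q_s$. One of them has type $(\ell,\ell',z)$ or $(\ell,\ell,\delta)$ on $Q_s$. Flatten it.

For the first type, its boundary in $F$ consists of two rigid curves and an odd non-rigid curve. By (F1) it has type $(\ell,\ell',z)$ in $F$ too. For the second type, all three curves are rigid, and the two that are parallel on $Q_s$ are isotopic in $F$ by Lemma~\ref{lem:nest}(3). So the types again correspond. In both cases the boundary curves provide $c_1$ and $c_2$.

\smallskip
\emph{Case 2: every non-exceptional $s$ is labelled.} Then some exceptional value has different labels on its two sides, and is therefore unlabelled. We write $Q$ for the surface at this value. Let $\gamma_1\in\D(\alpha')$ and $\gamma_2\in\D(\beta')$ be level curves on the two sides.

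Cut $Q$ along level curves that separate its singular heights. These curves persist for nearby $s$. Since $i(\gamma_1,\gamma_2)>0$, both curves lie in one piece $Y$, which is not a disk, an annulus or a pair of pants. An event at a spine takes place in a disk with at most one puncture, and a birth or death takes place in an annulus. So $Y$ is a neighborhood of a component $G$ of a level set containing two singular points, each a saddle or a puncture, whose heights are being exchanged.

The curves $\gamma_1,\gamma_2$ lie at heights between these two points, one before and one after the exchange. They can be drawn to cross only once along each edge of $G$ joining the two points, so $i(\gamma_1,\gamma_2)\le4$. If $Y$ were planar, it would be a four-holed sphere with no trivial boundary curve. This contradicts (F2) and Lemma~\ref{lem:small}(4).

Hence $G$ consists of two saddles joined by four edges, and $Y$ is a twice-holed torus. A model is the zero set of $a\cos x+b\cos y$ on the torus as $a/b$ passes through $1$. Let $x_+$ and $x_-$ be the upper and lower boundary curves of $Y$. The intermediate level sets are $\gamma_1\cup\gamma_1'$ and $\gamma_2\cup\gamma_2'$, and each curve of the first meets each curve of the second once. By Lemma~\ref{lem:small}(2), $\gamma_1$ and $\gamma_2$ are cut curves of $Q$. After reversing $f$ if necessary, one of the following holds on $Q$:
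\begin{enumerate}
\item[(a)] $x_+$ and $x_-$ are peripheral;
\item[(b)] $x_-$ is trivial, and $x_+$ is separating and hence rigid.
\end{enumerate}

\emph{Suppose the saddles have the same sign.} Flatten $Y$. Then $x_\pm$ bound the two complementary disks of $Y$ in the level torus. Choose a nonseparating curve $c_1\subset Y$ that is homologous to none of $\pm\alpha,\pm\beta,\pm\alpha',\pm\beta'$ on the respective tori. It is rigid on both. In case (a), $x_\pm$ are odd and so are peripheral in $F$. We take $c_2\subset Y$ disjoint from $c_1$, so that $c_1\cup c_2$ separates $x_+$ from $x_-$. In case (b), $x_+$ is rigid and so is a separating curve in $F$. We take $c_2=x_+$.

\emph{Suppose the saddles have opposite signs.} We derive a contradiction. Let $Y'$ be a neighborhood of $G$ in its level torus. Its four sectors at each saddle lie alternately in $W_1$ and $W_2$. A level above one saddle and below the other joins the sectors of the same $W_j$ at both saddles. So the boundary curves of $Y'$ are $\gamma_1,\gamma_1',\gamma_2,\gamma_2'$, and $Y'$ is a four-holed sphere. The curves $x_+$ and $x_-$ are the two remaining smoothings of $G$. They are non-isotopic in $Y'$, and each separates $\gamma_1\cup\gamma_1'$ from $\gamma_2\cup\gamma_2'$.

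In case (a), $\gamma_1'$ and $\gamma_2'$ are even. By Lemma~\ref{lem:small}(2) they are not $\alpha'$ or $\beta'$, so they are rigid. The curves $\gamma_1,\gamma_2$ are odd and non-rigid. By (F2), $Y'=F-\ell$, where $\ell=\gamma_1'=\gamma_2'$ is rigid. Then $x_\pm$ are non-rigid curves homologous to $\pm\ell$, so both lie in $\D(\alpha)$, say. They fill $Y'$, so $\ell=\alpha$. This contradicts the rigidity of $\ell$.

In case (b), all four boundary curves of $Y'$ are odd and non-rigid. So $Y'=F-\gamma$ for a cut curve $\gamma$, say $\gamma\in\D(\alpha)$. The curve $x_-$ is essential in $F$, even, non-rigid and disjoint from $\gamma$. Lemma~\ref{lem:small}(1) and (F2) give $x_-=\alpha$. Hence $x_+$ is nonseparating in $F$ and homologous to $\pm\alpha$.

The twice-punctured disk of $Q$ bounded by $x_+$ contains a pair of pants $Y_0$, among the pieces of $Q$, with one boundary curve parallel to $x_+$ and two peripheral ones. By Lemma~\ref{lem:nest} and (F1), its boundary in $F$ consists of $x_+$, a peripheral curve and a cut curve. This cut curve is homologous to $\pm\alpha$, so it misses both $\alpha$ and $x_+$. These fill $Y'$, so the cut curve is $\gamma$. Thus $Y_0$, like $Y$, projects into $F-\gamma$ up to isotopy.

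The annulus of $Q$ between $Y$ and $Y_0$ is a union of annuli foliated by level curves and of pairs of pants $(x_+,x_+,e)$ capped off by disks along $e$. In $F$, the curve $e$ is trivial or is a separating non-rigid curve. In the latter case $e\notin\D(\alpha)$, since otherwise $x_+=\alpha$. So $e\in\D(\beta)$, and $x_+$ is a longitude of the solid torus that $e$ cuts off $V_2$. As $\pi_2(S^3-K)=0$, in both cases the capped pair of pants is homotopic, relative to its boundary, into an annular neighborhood of $x_+$ in $F$.

Therefore the union of $Y$, $Y_0$ and this annulus is homotopic in $S^3-K$ into $F-\gamma$. The union carries $\pi_1(Q-K)$, which maps onto the knot group. The surface $F-\gamma$ lies in the boundary of the trivial 2-string tangle of Lemma~\ref{lem:disk}. So the knot group is generated by two meridians. A nontrivial knot with this property is 2-bridge, by Boileau and Zimmermann \cite{BZ}. This is the desired contradiction.
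\end{proof}

\section{Decompositions of hyperbolic knots}

\subsection{Annuli and pairs of pants in a solid torus}
We return to $(V,t)$, $\Delta$ and $\alpha$ as in Section 2.1. Let $S\subset V$ be an annulus or a pair of pants, incompressible in $V-t$, whose boundary meets $\alpha$ essentially. Put $\Bd S$ in minimal position with $\alpha$ and remove the circles of $S\cap\Delta$. By (F3), no arc of $S\cap\Delta$ cuts an unpunctured disk off $S$. So an outermost disk of $\Delta-S$ is a $\Bd$-compressing disk. It meets $S$ in an essential arc, and meets $F$ in an arc $b$ that is essential in $F-\Bd S$.

A nonseparating curve $\gamma$ is a \emph{power curve} if it misses a separating curve of $\D(\alpha)$ and $i(\gamma,\alpha)\ge2$. As in Section 2.2, it determines a solid torus $U\subset V-t$ that meets $F$ in a neighborhood of $\gamma$. We call the frontier of $U$ the \emph{power annulus}. The complement $V-U$ is a solid torus with a trivial arc, and $\gamma$ meets its curve $\alpha$ once.

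\begin{lem}\label{lem:ann}
Let $A\subset V-t$ be a properly embedded annulus with an essential boundary curve $\gamma\notin\D(\alpha)$. Then its boundary curves are isotopic in $F$, and $A$ is parallel into $F$ or is the power annulus of $\gamma$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:disk}, $A$ is incompressible. A $\Bd$-compression turns it into a disk in $V-t$, whose boundary $\delta$ bounds a pair of pants in $F$ together with $\Bd A$. We have $\delta\ne\alpha$ because $\delta$ misses $\gamma$. If $\delta$ is trivial, $A$ is parallel into $F$. Otherwise $\delta$ is separating and the pair of pants has type $(\gamma,\gamma,\delta)$. Then $A$ is obtained by pushing the union of this pair of pants and the disk into $V$. So $A$ is the power annulus if $i(\gamma,\alpha)\ge2$, and is parallel into $F$ if $i(\gamma,\alpha)=1$.
\end{proof}

\begin{lem}\label{lem:pants}
Let $c_1,c_2$ be disjoint non-isotopic essential curves, neither of which lies in $\D(\alpha)$ or is a power curve. Let $S\subset V$ be an incompressible pair of pants with the same boundary curves and number of punctures as a component of $F-c_1-c_2$. Then one of the following holds.
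\begin{enumerate}
\item $S$ is parallel to a component of $F-c_1-c_2$.
\item $S$ is a twice-punctured disk, and the once-holed torus $T\subset F$ bounded by $\Bd S$ contains a cut curve $\gamma$. The region between $S$ and $T$, with a neighborhood of $t$ removed, is $T\times[0,1]$, where $T=T\times1$ and $\gamma\times0$ is a meridian of $t$. No curve in $T$ meets $\alpha$ exactly once.
\end{enumerate}
\end{lem}
\begin{proof}
Take a $\Bd$-compression as above, and let $R$ be the component of $F-\Bd S$ containing $b$. If $R$ were an annulus, $S$ would be compressible.

Suppose $R$ is a pair of pants with $\Bd R=\Bd S$. The compression cuts each of $R$ and $S$ into one or two pieces, which are annuli or once-punctured disks. By Lemma~\ref{lem:ann} the annuli from $S$ are parallel into $F$. The punctured disks then have peripheral boundary, and are parallel into $F$ because $t$ is trivial. Each piece of $S$ has the same boundary as a piece of $R$. Indeed, the only other matching compatible with isotopy classes would give two annuli parallel into $F$ with interleaved boundaries, and these would intersect. Undoing the compression shows that $S$ is parallel to $R$.

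Suppose $S$ has type $(\ell,\ell,\delta)$ and $R$ is the twice-punctured disk. Then the compression gives an annulus from $\ell$ to a peripheral curve, contrary to Lemma~\ref{lem:ann}.

In the remaining case $S$ is a twice-punctured disk and $R=T$. The compression gives two once-punctured disks bounded by copies of a cut curve $\gamma\subset T$. Together with the annulus $T-b$ they bound a ball with an unknotted arc. Undoing the compression gives the product structure in (2).

Finally, suppose a curve $\kappa\subset T$ meets $\alpha$ once. By homology it meets $\gamma$ once, so $\Bd S$ bounds a neighborhood of $\kappa\cup\gamma$. Hence $i(\Bd S,\alpha)=2$, and $S\cap\Delta$ is a single arc. One of the two halves of $\Delta$ then has its arc $b$ in the twice-punctured disk of $F$, and (1) holds.
\end{proof}

\subsection{Recovering the second decomposition}

\begin{thm}\label{thm:hyp}
Let $P$ be a decomposition of a hyperbolic knot $K\subset S^3$ that is not 2-bridge. If $P$ has no flip curve, every decomposition of $K$ is isotopic to $P$. Otherwise $P$ has exactly one flip curve, and every decomposition of $K$ is isotopic to $P$ or to $P^*$.
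\end{thm}
\begin{proof}
By Proposition~\ref{prop:one}, it is enough to show that any decomposition $Q$ is isotopic to $P$ or to a flip of $P$. Take $c_1,c_2$ as in Proposition~\ref{prop:common}, with thin neighborhoods $N_1,N_2$. Let $E$ be the exterior of $K$.

\smallskip
\emph{Step 1: removing the power annuli.} If one of $c_1,c_2$ is a power curve of $V_i$, choose one and attach the corresponding solid torus $U_i\subset V_i$ to its neighborhood $N_j$. Call the resulting solid tori $X_1,X_2$. By Lemma~\ref{lem:k}, no curve is a power curve on both sides. So $X_j$ is fibered by copies of $c_j$, with at most one exceptional fiber.

The closure $B_i$ of $V_i-X_1-X_2$ is a solid torus with a trivial arc. Neither $c_j$ is a power curve of $B_i$: if $U_i$ was removed, each $c_j$ is separating or is homologous to a longitude. Let $E'$ be the closure of $E-X_1-X_2$. Then $P\cap E'$ consists of two incompressible pairs of pants $R_1,R_2$, which cut $E'$ into the handlebodies $H_i=B_i\cap E$.

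Consider an annulus in $H_i$ each of whose boundary curves is parallel in $\Bd H_i$ to $c_1$, $c_2$ or a meridian of $K$. It is parallel into $\Bd H_i$. This follows from Lemma~\ref{lem:ann} unless both curves are meridians. In that case the annulus cuts off a solid torus, which is a product because the meridian is primitive in $\pi_1(H_i)$.

\smallskip
\emph{Step 2: surfaces in $E'$.} Let $\Sigma\subset E'$ be a disjoint union of incompressible annuli and pairs of pants, bounded by fibers and meridians. We claim that $\Sigma$ can be isotoped off $R_1\cup R_2$, and that its annuli are boundary-parallel.

Make the boundaries disjoint and minimize the number of intersection curves. These curves are boundary-parallel in both surfaces. If there are any, some annulus of $\Sigma$ in some $H_i$ runs from $\Bd\Sigma$ to $R_1\cup R_2$. By Step 1 it is parallel into $\Bd H_i$. Pushing a collar of $R_1\cup R_2$ across the parallelism reduces the intersection, a contradiction. The assertion about annuli now follows from Step 1.

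\smallskip
\emph{Step 3: positioning $Q$.} The manifold $E-N_1-N_2$ is irreducible, being a union of handlebodies along incompressible surfaces. The two pairs of pants of $Q$ in it are incompressible, by Lemma~\ref{lem:nest}(1) applied to $Q$. So we can make them meet the power annuli in essential closed curves only. Then $Q\cap X_j$ consists of annuli bounded by fibers, and $Q\cap E'$ consists of two pairs of pants and some annuli.

By Step 2 we can push the latter annuli into $X_1\cup X_2$. After this, each $Q\cap X_j$ is one annulus, with core $c_j$ on $Q$, and $Q\cap E'$ consists of two pairs of pants $S_1,S_2$. By Step 2 again, these can be made disjoint from $R_1\cup R_2$.

The roles of $P$ and $Q$ are now symmetric. Indeed, let $B_i'$ be the closure of $W_i-X_1-X_2$. By Lemma~\ref{lem:ann}, it is obtained from $W_i$ by removing collars and at most one solid torus bounded by a power annulus. So it is a solid torus with a trivial arc. Neither $c_j$ is a power curve of $B_i'$, by Step 2. Thus Lemma~\ref{lem:pants} applies to each $S_j$ in the $B_i$ containing it, and to each $R_j$ in the $B_i'$ containing it.

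\smallskip
\emph{Step 4: $S_1\cup S_2$ is isotopic to $R_1\cup R_2$ in $E'$.} Suppose first that $c_2$ is nonseparating. Each $S_j$ is parallel to $R_1$ or $R_2$, and each $R_j$ is parallel to $S_1$ or $S_2$. So either the surfaces are parallel in pairs or all four are parallel. Both cases give the claim.

Now let $c_2$ be separating, with $R_2$ and $S_2$ the twice-punctured disks. Then $S_1$ is parallel to $R_1$, and we may assume $S_1=R_1$. Suppose that $S_2$ is not parallel to $R_2$, and say $S_2\subset B_1$. By Lemma~\ref{lem:pants}(2), the once-holed torus $T_1\subset\Bd B_1$ contains a cut curve $\gamma$. The region between $T_1$ and $S_2$ is one of the $B_i'$, say $B_1'$.

Apply the lemma to $R_2\subset B_2'$. The region between $R_2$ and the once-holed torus $T_2\subset\Bd B_2'$ is $B_2$. So $H_2=T_2\times[0,1]$, with a meridian of $K$ of the form $\gamma_2\times0$. We now choose a curve $\kappa\subset T_2$.

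If $X_1$ has no exceptional fiber, then $B_i=V_i$ and $T_1=T_2$ up to collars. The curves $\gamma$ and $\gamma_2$ meet once, by homology. Put $\kappa=\gamma$.

Suppose $X_1$ has an exceptional fiber. By the last assertion of Lemma~\ref{lem:pants}(2), the solid torus containing it is attached neither to $B_1$ in the decomposition $P$ nor to $B_2'$ in the decomposition $Q$. So it is attached to $B_2$ and to $B_1'$ respectively. Then $c_1$ is a longitude of both, and meets each of $\gamma_2$ and $\gamma$ once. Put $\kappa=c_1$.

In either case $B_1=V_1$ up to collars, so $\gamma\in\D(\alpha)$. The curve $\kappa$ meets $\gamma_2$ once and $\gamma$ at most once. Let $e\subset T_2$ be the essential arc disjoint from $\kappa$. Then $e\times[0,1]$ is a disk in $V_2$ that makes $K\cap V_2$ parallel into $P$. The frontier of its neighborhood is a disk bounded by a separating curve of $\D(\beta)$. This curve meets $\gamma$ at most twice, contrary to Lemma~\ref{lem:small}(3). So $S_2$ is parallel to $R_2$.

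\smallskip
\emph{Step 5: conclusion.} We may now assume that $Q\cap E'=P\cap E'$. In the solid torus $X_j$, the annuli $Q\cap X_j$ and $P\cap X_j$ have the same boundary. Either they are isotopic relative to it, or $X_j$ has an exceptional fiber and they lie on opposite sides of that fiber. So $Q$ is obtained from $P$ by moving some of the $U_i$ to the other side. If none moves, $Q$ is isotopic to $P$.

Suppose there is only one $U_i$, say $U_1$ attached along $c_j$, and it moves. Then $c_j$ is a power curve of both $V_1$ and $V_2\cup U_1$. So it is a flip curve of type $(p,1)$, and $Q=P^*$.

Suppose both $U_1$ and $U_2$ exist and one moves. Each side of $Q$ contains at most one of them, so both move. Then in each $B_i$, both $c_1$ and $c_2$ meet the meridian disk $\Delta$ once. Cutting along $\Delta$ leaves a ball with an unknotted arc, so $H_i$ is a product between $R_1$ and $R_2$. Hence $E'$ is a bundle over the circle with fiber a pair of pants, and is Seifert fibered. Its Dehn filling $E$ cannot be hyperbolic, so this case does not occur.
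\end{proof}

\section{Classification}

A \emph{stabilization} of a 2-bridge sphere is the decomposition obtained by tubing it along one of the four arcs of the knot.

\begin{thm}\label{thm:class}
Two diagrams represent the same knot in $S^3$ if and only if one of the following holds.
\begin{enumerate}
\item They are equivalent.
\item They are equivalent to $D(k,h;p,q,\epsilon)$ and $D(k,h;q,p,\epsilon)$ for some $k,h,p,q,\epsilon$.
\item They come from stabilizations of 2-bridge spheres of $b(n,h)$ and $b(n,h')$, with $h'\equiv h^{\pm1}\pmod n$.
\end{enumerate}
Every knot in $S^3$ has at most two diagrams up to equivalence.
\end{thm}
\begin{proof}
The conditions are sufficient by \eqref{eq:flip} and \cite{Sch}. For the converse and the last assertion, recall that a knot is trivial, a torus knot, a satellite or hyperbolic. For hyperbolic knots that are not 2-bridge we apply Theorem~\ref{thm:hyp}. The other cases are known, as follows.

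In every diagram of the trivial knot, $\alpha$ and $\beta$ miss a common separating curve \cite{Sa}, so the diagram is unique. A torus knot has only one decomposition (\cite[Theorem 3]{Mo}; see \cite[Section 1]{GH}).

Every decomposition of a nontrivial 2-bridge knot is a stabilization \cite{KS}, and the 2-bridge sphere is unique \cite{Sch}. An involution of the bridge sphere that extends over both tangles exchanges the two arcs on a given side. So there are at most two diagrams.

Every diagram of a satellite knot has a satellite curve with $p,q\ge2$ \cite[Theorem III]{H1}. We argue as in \cite{MS}. Here $k\ge2$, and the exterior of $b(2k,h)$ is hyperbolic \cite{Me} or is a cable space in which $\ell$ is not a fiber. So $\Bd N$ is the only torus of the JSJ decomposition. Hence the knot determines $\{p,q\}$, $\epsilon$ and the link $b(2k,h)$. By \cite{Sch} it determines $k$, and $h$ up to inversion. By \eqref{eq:transpose}, the diagram is one of the two in \eqref{eq:flip}.
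\end{proof}

The theorem decides when two normal forms of \cite{CK} give the same knot in $S^3$. A Schubert's normal form specifies an arc on $P$ parallel to $K\cap V_2$, and $\beta$ is the meridian of $V_2$ that misses this arc. A Conway's normal form specifies the gluing map, and hence $\beta$. Equivalence of diagrams is an isomorphism of the finite cell decompositions of the torus given by $\alpha\cup\beta$ in minimal position, with the punctures marked. Only finitely many exceptional pairs need to be compared with a given diagram. In (2) we may assume $k\ge2$, since $k=1$ gives torus knots, and $i(\alpha,\beta)\ge pq(k-1)$. In (3) we have $i(\alpha,\beta)=n$.

\begin{coro}\label{coro:twist}
Suppose that $D(k,h;p,1,\epsilon)$, with $p\ge2$, represents a hyperbolic knot $K$ that is not 2-bridge. Then $k$, $p$, $\epsilon$ and the set $\{h,h^{-1}\}$ mod $2k$ are invariants of $K$, and $K$ is chiral. The knot has two inequivalent diagrams if and only if $h^2\not\equiv1\pmod{2k}$.
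\end{coro}
\begin{proof}
By Theorem~\ref{thm:hyp} and \eqref{eq:transpose}, the diagrams of $K$ are $D(k,h^{\pm1};p,1,\epsilon)$. By Proposition~\ref{prop:one}, an equivalence of such diagrams preserves the flip curve. As $p\ne1$, it does not exchange the sides, and so it preserves all the parameters. Taking the mirror image changes the sign of $\epsilon$.
\end{proof}

For example, the closure of the 3-braid $\sigma_1\sigma_2^{-1}$ together with its axis is the link $b(10,3)$. Adding two full twists gives the $(-2,3,7)$-pretzel knot, up to mirror image. Since $3^2\not\equiv1\pmod{10}$, this knot has exactly two diagrams, $D(5,3;2,1,\epsilon)$ and $D(5,7;2,1,\epsilon)$, and exactly two decompositions up to isotopy. So the bounds in Theorems~\ref{thm:hyp} and~\ref{thm:class} are sharp.

\begin{thebibliography}{99}
\bibitem{BZ} M. Boileau and B. Zimmermann, \emph{The $\pi$-orbifold group of a link}, Math. Z. 200 (1989), 187--208.
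\bibitem{CM} A. Cattabriga and M. Mulazzani, \emph{All strongly-cyclic branched coverings of $(1,1)$-knots are Dunwoody manifolds}, arXiv:math/0309298.
\bibitem{CK} D. H. Choi and K. H. Ko, \emph{Parameterizations of 1-bridge torus knots}, arXiv:math/0112102.
\bibitem{Fr} J. Fr\'\i as, \emph{On a parameterization of $(1,1)$-knots}, arXiv:2108.04404.
\bibitem{GH} H. Goda and C. Hayashi, \emph{Genus two Heegaard splittings of exteriors of 1-genus 1-bridge knots}, arXiv:1009.2134.
\bibitem{H1} C. Hayashi, \emph{Satellite knots in 1-genus 1-bridge positions}, Osaka J. Math. 36 (1999), 711--729.
\bibitem{H2} C. Hayashi, \emph{1-genus 1-bridge splittings for knots}, Osaka J. Math. 41 (2004), 371--426.
\bibitem{HS} D. J. Heath and H.-J. Song, \emph{Unknotting tunnels for $P(-2,3,7)$}, J. Knot Theory Ramifications 14 (2005), 1077--1085.
\bibitem{KS} T. Kobayashi and O. Saeki, \emph{The Rubinstein--Scharlemann graphic of a 3-manifold as the discriminant set of a stable map}, Pacific J. Math. 195 (2000), 101--156.
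\bibitem{Li} T. Li, \emph{Saddle tangencies and the distance of Heegaard splittings}, arXiv:math/0701396.
\bibitem{Me} W. Menasco, \emph{Closed incompressible surfaces in alternating knot and link complements}, Topology 23 (1984), 37--44.
\bibitem{Mo} K. Morimoto, \emph{On minimum genus Heegaard splittings of some orientable closed 3-manifolds}, Tokyo J. Math. 12 (1989), 321--355.
\bibitem{MS} K. Morimoto and M. Sakuma, \emph{On unknotting tunnels for knots}, Math. Ann. 289 (1991), 143--167.
\bibitem{Ra} J. Rasmussen, \emph{Knot polynomials and knot homologies}, Fields Inst. Commun. 47 (2005), 261--280.
\bibitem{RS} H. Rubinstein and M. Scharlemann, \emph{Comparing Heegaard splittings of non-Haken 3-manifolds}, Topology 35 (1996), 1005--1026.
\bibitem{Sa} T. Saito, \emph{Genus one 1-bridge knots as viewed from the curve complex}, Osaka J. Math. 41 (2004), 427--454.
\bibitem{Sc} M. Scharlemann, \emph{Local detection of strongly irreducible Heegaard splittings}, Topology Appl. 90 (1998), 135--147.
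\bibitem{Sch} H. Schubert, \emph{Knoten mit zwei Br\"ucken}, Math. Z. 65 (1956), 133--170.
\bibitem{To} M. Tomova, \emph{Multiple bridge surfaces restrict knot distance}, arXiv:math/0511139.
\end{thebibliography}

\end{document}
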